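\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\Ivol}{\operatorname{Ivol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\lc}{\mathrm{lc}}
\newcommand{\lf}{\lfloor}
\newcommand{\rf}{\rfloor}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
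\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{On the plurigenera and Iitaka volumes of log canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a positive integer $d$ and a set $\Gamma\subset[0,1]$ satisfying the descending chain condition (DCC). We prove that every sequence of $d$-dimensional projective log canonical pairs with coefficients in $\Gamma$ has a subsequence along which all plurigenera are simultaneously non-decreasing. The DCC for Iitaka volumes is the leading-order part of this statement. It also follows that the Iitaka volume determines the whole sequence of plurigenera up to finitely many possibilities.

For every Iitaka dimension $0<\kappa<d$, we further prove that the set of Iitaka volumes is closed whenever $\Gamma$ is closed. Chen, Han and Liu had obtained this for $\kappa=1$ and $d\le 3$.
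\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All varieties in this paper are complex.

The \emph{plurigenera} of a projective log canonical (lc) pair $(X,B)$ are the numbers
\[
P_m(X,B)=h^0\bigl(X,\sO_X(mK_X+\lf mB\rf)\bigr),\qquad m\ge1 .
\]
Their order of growth is the Iitaka dimension $\kappa=\kappa(K_X+B)$. When $\kappa\ge0$, their leading coefficient is the \emph{Iitaka volume}
\[
\vol_\kappa(K_X+B)=\limsup_{m\to\infty}\frac{P_m(X,B)}{m^\kappa/\kappa!}.
\]
As in \cite{CHL25}, we write $\Ivol_\lc^\Gamma(d,\kappa)$ for the set of Iitaka volumes of projective lc pairs of dimension $d$ and Iitaka dimension $\kappa$ with coefficients in $\Gamma$. Chen, Han and Liu proposed the following lc version of a conjecture of Zhan Li \cite{Li24}.

\begin{conj}[{\cite[Conjecture 1.1]{CHL25}}]\label{conj:dcc}
If $0<\kappa<d$ and $\Gamma\subset[0,1]$ satisfies the DCC, then so does $\Ivol_\lc^\Gamma(d,\kappa)$.
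\end{conj}

The case $\kappa=d$ is a theorem of Hacon, McKernan and Xu \cite{HMX14}. Birkar \cite{Bir21} treated Iitaka fibrations with a polarization of fixed volume on the general fiber. The main theorem of \cite{CHL25} is Conjecture~\ref{conj:dcc} for $d\le3$, and Filipazzi and Xu \cite{FX26} reached $\kappa\ge d-3$. Recently OpenAI established the existence of good minimal models, the index conjecture, and a bound for the denominators of moduli parts \cite{OAI26a,OAI26b,OAI26c}. Hu, Liu and Shen \cite[Corollary 1.2]{HLS26} then proved Conjecture~\ref{conj:dcc} in all dimensions for $\Gamma\subset\QQ$.

Our main result shows that the chain condition holds for the entire sequence of plurigenera, and not only for its leading coefficient.

\begin{thm}\label{thm:main}
Let $d$ be a positive integer and $\Gamma\subset[0,1]$ a DCC set of real numbers. Let $(X_i,B_i)$, $i\ge1$, be projective lc pairs of dimension $d$ with coefficients in $\Gamma$. Then, after passing to a subsequence,
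\[
P_m(X_i,B_i)\le P_m(X_j,B_j)\qquad\text{for all $i<j$ and all $m\ge1$.}
\]
\end{thm}

Thus the sequences $(P_m(X,B))_{m\ge1}$ are \emph{well-quasi-ordered}: under termwise comparison they contain neither an infinite descending chain nor an infinite antichain. Letting $m\to\infty$ recovers Conjecture~\ref{conj:dcc}. For Calabi--Yau pairs the theorem is equivalent to the boundedness of indices. It is not a formal consequence of the DCC for volumes and effective birationality. Both of these hold for generalized lc pairs of general type, whereas Theorem~\ref{thm:main} fails for such pairs already in dimension two (Example~\ref{ex:gen}).

\begin{cor}\label{cor:finite}
Let $\mathfrak P$ be any class of projective lc pairs of dimension $d$ with coefficients in a fixed DCC set.
\begin{enumerate}
\item There are finitely many pairs $(X_k,B_k)\in\mathfrak P$ with the following property: for each $(X,B)\in\mathfrak P$ there is a $k$ such that $P_m(X,B)\ge P_m(X_k,B_k)$ for all $m$.
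\item The pairs in $\mathfrak P$ with a given Iitaka volume have only finitely many sequences of plurigenera.
\end{enumerate}
\end{cor}

We next turn to limits of Iitaka volumes. Let $\Gamma$ be a closed DCC set. Filipazzi \cite{Fil20a} proved that $\Ivol^\Gamma_\lc(d,d)$ is closed if $1\in\Gamma$. By \cite[Theorem 1.4]{CHL25}, $\Ivol^\Gamma_\lc(d,1)$ is closed for $d\in\{2,3\}$. For larger $d$, the argument there is conditional on good minimal models and bounded complements. We treat all intermediate Iitaka dimensions.

\begin{thm}\label{thm:closed}
Let $0<\kappa<d$, and let $\Gamma\subset[0,1]$ be a DCC set with closure $\overline\Gamma$. Then
\[
\overline{\Ivol^\Gamma_\lc(d,\kappa)}\subset\Ivol^{\overline\Gamma}_\lc(d,\kappa).
\]
In particular, $\Ivol^\Gamma_\lc(d,\kappa)$ is closed if $\Gamma$ is closed, whether or not $1\in\Gamma$. Its accumulation points are rational if $\overline\Gamma\subset\QQ$.
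\end{thm}

The proofs use the recent preprints cited above, in the form recorded in Theorem~\ref{thm:inputs}. As in \cite{HMX13,HMX14,Bir21}, when the volumes are bounded we place birational models of the Iitaka bases in one log smooth family. Each log canonical ring is then cut out of a fixed ring by finitely many monomial conditions. A variant of Maclagan's theorem on monomial ideals \cite{Mac01} makes these conditions nested along a subsequence.

The main difficulty is to compare different members of the family, because plurigenera of generalized lc pairs are not deformation invariant. In Section~\ref{sec:cusp} we write $P_m(X,B)$ as a sum, over the lc centers of the Iitaka base, of dimensions of spaces of \emph{cusp forms}. We also show that every center carries a generalized pair with bounded denominators. This part builds on the Ambro--Fujino vanishing theorems and on Koll\'ar's theory of crepant log structures. In Section~\ref{sec:family} we put the centers in families too, and compare their cusp forms. The results above are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:remarks} contains the example.

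\medskip
\noindent{\bf Notation and Conventions.}
\begin{itemize}
\item We write $B\in\Gamma$ if the nonzero coefficients of $B$ lie in $\Gamma$. In Sections \ref{sec:prelim}--\ref{sec:family} we fix $d$ and a DCC set $\Gamma\supset\{0,1\}$. \emph{Uniform} means depending only on $d$ and $\Gamma$.
\item $R(X,B)=\bigoplus_{m\ge0}H^0(X,mK_X+\lf mB\rf)$ is viewed as a ring of rational pluricanonical forms.
\item $B^{[m]}=\lf mB\rf/m$, so that $R(X,B^{[m]})_m=R(X,B)_m$.
\item The letter $a$ denotes log discrepancies. The order of an $\RR$-Cartier divisor along a prime divisor on another model is computed after pulling back.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
For pairs we follow \cite{Kol13}, and for generalized pairs \cite{BZ16}. Minimal models are taken to be $\QQ$-factorial and dlt, with coefficient $1$ on extracted divisors. Passing to a minimal model does not change $R(X,B)$.

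\subsection{Well-quasi-orders}

\begin{lem}[cf.~\cite{Mac01}]\label{lem:wqo}
Let $\sT$ be a finite disjoint union of finite products of well-ordered sets, each product having the componentwise order.
\begin{enumerate}
\item Every subset of $\sT$ has finitely many minimal elements, and each of its elements lies above one of them.
\item Every sequence of subsets $\sC_i\subset\sT$ has a subsequence such that, for $i<j$, each element of $\sC_j$ lies above an element of $\sC_i$.
\end{enumerate}
\end{lem}
\begin{proof}
The set $\sT$ is well-quasi-ordered, which gives (1). In a well-quasi-order, every downward closed set is a finite union of directed downward closed sets. In $\sT$ the latter are products of initial segments, so they are well-quasi-ordered by inclusion. By Higman's lemma \cite{Hig52}, so are their finite unions. To get (2), apply this to the complements of the upward closures of the $\sC_i$.
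\end{proof}

The set $\widetilde\Gamma=\Gamma\cup\{\lf mb\rf/m\mid b\in\Gamma,\ m\ge1\}$ satisfies the DCC. Indeed, if $\lf m_ib_i\rf/m_i$ were strictly decreasing, we could assume that $m_i\to\infty$ and that $b_i$ is non-decreasing. The terms would then be at most their limit $\lim b_i$, which is absurd.

\subsection{Minimal models, indices and generalized pairs}

\begin{thm}\label{thm:inputs}
\leavevmode
\begin{enumerate}
\item {\rm(\cite{OAI26a}, \cite[Theorem 1.1]{HJL26})} Let $(X,B)$ be an lc pair with an $\RR$-boundary, projective over a quasi-projective variety $Z$. If $K_X+B$ is pseudo-effective over $Z$, then $(X,B)$ has a good minimal model over $Z$.
\item {\rm(\cite{OAI26b}, \cite[Corollary 1.5]{HLS26})} Given $n$ and a DCC set $\Phi\subset[0,1]\cap\QQ$, there is $p>0$ such that $p(K_S+B_S)\sim0$ for every projective slc pair $(S,B_S)$ of dimension $n$ with $B_S\in\Phi$ and $K_S+B_S\sim_\QQ0$.
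\item {\rm(\cite{OAI26c}, \cite[Theorem 1.6]{HLS26})} Let $f\colon X\to Z$ be a contraction and $B$ a $\QQ$-divisor which is an lc boundary on the generic fiber. Suppose that $K_X+B+\frac1r\ddiv\varphi=f^*H$ for a rational function $\varphi$. Then the moduli part $\bM$ determined by this equality has $p\bM$ b-Cartier, where $p$ depends only on $r$ and $\dim X$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:gpairs}
Fix positive integers $n,p$ and a DCC set $\Phi$. Let $(Z,B_Z+\bM)$ be a projective generalized lc pair of dimension $n$ such that $B_Z\in\Phi$, $p\bM$ is b-Cartier, and $H=K_Z+B_Z+\bM_Z$ is big.
\begin{enumerate}
\item {\rm(\cite[Theorem 1.3]{BZ16})} The system $|\lf NH\rf|$ is birational for some $N=N(n,p,\Phi)$.
\item {\rm(\cite[Theorem 1.2]{Bir21})} Suppose that $\vol(H)<v$. Then $Z$ has a log smooth birational model $(W,\Sigma)$ in a bounded family depending only on $n,p,\Phi,v$, with the following properties. The reduced divisor $\Sigma$ contains the transform of $\Supp B_Z$ and the exceptional divisors of $W\dashrightarrow Z$. The b-divisor $\bM$ descends to $W$, and $A-\bM_W$ is pseudo-effective for some very ample $A\le\Sigma$.
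\end{enumerate}
\end{thm}

\subsection{Canonical bundle formulas}\label{sec:cbf}

\begin{defn}
A \emph{fibered pair} $f\colon(X,B)\to Z$ consists of a projective $\QQ$-factorial dlt pair of dimension $d$ and a contraction onto a projective variety, such that $\dim Z>0$, $K_X+B\sim_{\RR,Z}0$, and the horizontal part of $B$ is rational.

A \emph{form} of degree $n>0$ is a nonzero rational $n$-canonical form $\psi$ on $X$ such that $\frac1n\ddiv\psi+B$ is vertical. For such a form,
\[
\tfrac1n\ddiv\psi+B=f^*\Delta_\psi
\]
for a unique $\RR$-Cartier divisor $\Delta_\psi$ on $Z$. We fix a form $\theta$ of least degree $r$ and put $H=\Delta_\theta$. The fibered pair is \emph{minimal} if $H$ is ample.
\end{defn}

The forms of degree $n$ exist only for $r\mid n$, and they are the $\varphi\theta^{n/r}$ with $\varphi\in\CC(Z)^*$. The nonzero elements of $R(X,B)_n$ are the forms with $\Delta_\psi\ge0$. If an lc pair has Iitaka dimension $\kappa>0$, then a good minimal model, mapped to its ample model, is a minimal fibered pair. In this case $\dim Z=\kappa$ and the Iitaka volume is $\vol(H)$.

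Let $E$ be a vertical prime divisor over $X$. Then $\ord_E$ restricts to $e_E\ord_F$ on $\CC(Z)$, for a prime divisor $F$ over $Z$ and an integer $e_E\ge1$. We write $E\to F$. By the canonical bundle formula, the numbers
\[
a(F)=\min_{E\to F}a(E)/e_E
\]
are the log discrepancies of a generalized lc pair $(Z,B_Z+\bM)$ with $K_Z+B_Z+\bM_Z=H$. For a form $\psi$ of degree $n$ we put
\begin{equation}\label{eq:ell}
\begin{aligned}
\ell_E(\psi)&=a(E)+\ord_Ef^*\Delta_\psi=1+\tfrac1n\ord_E\psi,\\
\ell_F(\psi)&=a(F)+\ord_F\Delta_\psi=\min_{E\to F}\ell_E(\psi)/e_E .
\end{aligned}
\end{equation}
The first line also makes sense for horizontal $E$. The right-hand sides do not involve $B$, and $\ell_F(\theta)=1+\mult_F(\bK+\bM)$, where $\bK$ is the canonical b-divisor. Hence $\ell_F$ and $\bM$ do not change when the pair is modified away from the generic fiber.

Suppose that $B\in\Gamma$. Then $B_Z$ has coefficients in a uniform DCC set, by the ACC for lc thresholds \cite{HMX14}. By Theorem~\ref{thm:inputs}, there is a uniform $p$ such that $r\mid p$ and $p\bM$ is b-Cartier. We will replace $p$ by uniform multiples without comment.

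The \emph{lc centers} of $f$ are $Z$ and the images of the lc centers of $(X,B)$. Equivalently, they are $Z$ and the centers of the divisors $F$ with $a(F)=0$. For rational $B$, an intersection of lc centers is a union of lc centers \cite[Section 4.4]{Kol13}. We denote by $\partial V$ the union of the lc centers properly contained in $V$.

\subsection{Extension of sections}

\begin{lem}\label{lem:AF}
Let $f\colon(X,B)\to Z$ be a contraction from an lc pair, with $K_X+B\sim_\QQ f^*H$ and $mB$ integral. Let $h\colon X'\to X$ be a log resolution and $g=f\circ h$. Write $K_{X'}+B'=h^*(K_X+B)$, let $S'$ be the coefficient one part of $B'$, and put
\[
D=mK_{X'}+S'+\lceil(m-1)B'\rceil .
\]
Then $D\ge\lf m(K_{X'}+B')\rf$ and $h_*\sO(D)=\sO(m(K_X+B))$.

Let $S_1,S_2$ be reduced divisors with $S_1+S_2\le S'$, such that no stratum of $(X',S'-S_1-S_2)$ maps into $g(S_2)$. Then
\[
g_*\sO_{X'}(D-S_1)\longrightarrow g_*\sO_{S_2}(D-S_1)
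\]
is surjective. If $Z$ is projective, $H$ is ample and $m\ge2$, then it is surjective on global sections.
\end{lem}
\begin{proof}
For $b<1$ we have $\lceil(m-1)b\rceil\ge\lf mb\rf$, with equality if $b\ge0$ and $mb\in\ZZ$. This gives the first assertion. Next,
\[
D-S_1-S_2\sim_\QQ K_{X'}+(S'-S_1-S_2)+\{-(m-1)B'\}+(m-1)g^*H .
\]
By the Ambro--Fujino theorem \cite[Theorem 6.3]{Fuj11}, every associated prime of $R^1g_*\sO(D-S_1-S_2)$ is the generic point of the image of a stratum of $(X',S'-S_1-S_2)$. The image of the connecting map is supported in $g(S_2)$, so it is zero. In the ample case the same theorem gives $H^1(Z,g_*\sO(D-S_1-S_2))=0$.
\end{proof}

A \emph{log smooth family} $(\sW,\Sigma)\to T$ is projective over a smooth variety, with $\Sigma$ reduced, and with $\sW$ and all strata smooth over $T$ with irreducible fibers. We write $A_\Sigma$ for the log discrepancy with respect to a fiber $(\sW_t,\Sigma_t)$. A prime divisor $F$ over $\sW_t$ is \emph{toroidal} if $A_\Sigma(F)=0$. Otherwise $A_\Sigma(F)\ge1$. A toroidal divisor is determined by a stratum and a primitive vector of positive weights, so we identify the toroidal divisors of different fibers.

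\begin{lem}\label{lem:inv}
Let $(\sW,\Sigma)\to T$ be a log smooth family, $M$ a $\QQ$-divisor, and $0\le\Theta\le\Sigma$ an $\RR$-divisor. Put $L=K_{\sW/T}+\Theta+M$, and let $T_0$ be the set of closed points $t$ such that $M_t$ is nef.
\begin{enumerate}
\item $\vol(L_t)$ is constant on $T_0$.
\end{enumerate}
Assume that this volume is positive.
\begin{enumerate}\setcounter{enumi}{1}
\item For toroidal $F$, let $\lambda_F(t)=\inf\{\ord_F(\Sigma_t-\Theta_t+D)\mid 0\le D\sim_\QQ L_t\}$. Then $\min\{1,\lambda_F(t)\}$ is constant on $T_0$.
\item If $\lf\Theta\rf=0$, $m\ge2$ and $mL$ is integral, then $h^0(mL_t)$ is constant on $T_0$.
\end{enumerate}
\end{lem}
\begin{proof}
We use \cite[Theorem 1.8]{HMX13}. It says that in a log smooth family of lc pairs the volume is constant, and that for klt pairs of general type all sufficiently divisible plurigenera are constant. Let $A$ be ample and $\epsilon>0$ rational. Over a neighborhood of any two points of $T_0$, the divisor $M+\epsilon A$ is ample, so it can be represented by a general boundary with small coefficients. Hence the theorem applies to $L+\epsilon A$ when $\Theta$ is rational. Continuity of the volume gives (1).

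For (2), make a toroidal blow-up on which $F$ appears, and give the new divisors coefficient $1$. This does not change the section ring. By \cite[Theorem A]{FKL16}, subtracting an effective divisor from a big $\RR$-divisor preserves the volume if and only if it preserves all sections of all multiples. So lowering the coefficient of $F$ to $c\ge0$ preserves the volume on $\sW_t$ if and only if $\lambda_F(t)\ge1-c$. Now apply (1).

For (3) we use the multiplier ideal method of Siu and Kawamata. We may assume that $T$ is an affine curve. It suffices to extend a section of $mL_t$, $t\in T_0$, over a neighborhood of $t$. Let $D$ be its divisor.

Very general points lie in $T_0$, so $L$ is big over $T$ by (1). Write $L\sim_\QQ A+N$ with $A$ ample and $N\ge0$ containing no fiber. Choose a rational $0<\eta<1$ such that $(\sW_t,\Theta_t+\eta N_t)$ is klt. Put $c=m-1-\eta$, and choose a rational $0<\epsilon<\eta/c$. Sections of divisible multiples of $(L+\epsilon A)_t$ extend. So there is $0\le\Xi\sim_\QQ L+\epsilon A$ with $\Xi_t=\frac1mD+\epsilon A'$, where $A'\sim_\QQ A_t$ is general.

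Put $\Psi=\Theta+\eta N+c\,\Xi$. Then
\[
mL-K_{\sW/T}-\Psi\sim_\QQ M+(\eta-c\epsilon)A
\]
is ample near $t$. The divisor $\Psi_t$ is at most $D$ plus a klt boundary, so $\sO(-D)\subset\mathcal J(\sW_t,\Psi_t)$. The section now extends by Nadel vanishing and the restriction sequence for multiplier ideals \cite[Section 9.5]{Laz04}.
\end{proof}

\section{Cusp forms on log canonical centers}\label{sec:cusp}

\begin{defn}
Let $V$ be an lc center of a fibered pair, and $V^\nu$ its normalization. A form $\psi$ is a \emph{unit at $V$} if $V\not\subset\Supp\Delta_\psi$. We call $V$ a \emph{$\QQ$-center} if it has a unit. In that case we fix a unit $\theta_V$ of least degree $r_V$ and put $H_V=\Delta_{\theta_V}|_{V^\nu}$. The degrees of units are the positive multiples of $r_V$.

For $r_V\mid m$, a \emph{form of degree $m$ on $V$} is an expression $\psi=\varphi\theta_V^{m/r_V}$ with $\varphi\in\CC(V)^*$. Its divisor on $V^\nu$ is $\Delta_\psi=H_V+\frac1m\ddiv\varphi$. It is a \emph{cusp form} if $\Delta_\psi\ge0$ and $\Supp\Delta_\psi$ contains the preimage of $\partial V$. The cusp forms of degree $m$, together with $0$, form a vector space $C_m(V)$.
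\end{defn}

\subsection{Indices at lc centers and rounding of the boundary}
The passage from slc indices to local indices in the next lemma goes back to Fujino \cite{Fuj01}.

\begin{lem}\label{lem:index}
There are a uniform finite set $\Gamma_0$ and a uniform integer $p$ with the following property. Let $f\colon(X,B)\to Z$ be a contraction from a $\QQ$-factorial dlt pair of dimension $d$, with $B\in\Gamma$ and $K_X+B\sim_{\RR,Z}0$. Let $V$ be $Z$ or the image of an lc center of $(X,B)$.
\begin{enumerate}
\item The components of $B$ whose images contain $V$ have coefficients in $\Gamma_0$.
\item If these coefficients are rational, then $p(K_X+B)\sim0$ over a neighborhood of the generic point of $V$.
\end{enumerate}
In particular, $r_V\mid p$ for every $\QQ$-center $V$.
\end{lem}
\begin{proof}
If $V=Z$, apply the global ACC \cite[Theorem 1.5]{HMX14} and Theorem~\ref{thm:inputs}(2) to the general fiber. Assume that $V\ne Z$. We shrink $Z$ freely around the generic point of $V$.

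After extracting an lc place, the sum $S$ of the components of $\lf B\rf$ with image $V$ is nonzero. Run a $(K_X+B-\epsilon S)$-MMP over $Z$ with ample scaling. It terminates by Theorem~\ref{thm:inputs}(1) and \cite[Theorem 1.9]{Bir12}. Each step is crepant for $(X,B)$ and $S$-positive, so $S$ is never entirely contracted. At the end $-S$ is nef over $Z$. As the fibers are connected, $\Supp S$ is then the full preimage of $V$.

Let $B_0$ be a component of $B$ with coefficient $b<1$ whose image contains $V$. It either survives or is contracted by an $S$-positive contraction. In both cases, on some model it meets a component $S_0$ of $S$ in a divisor of $S_0$ dominating $V$. Adjunction makes a general fiber of $S_0^\nu\to V$ a numerically trivial lc pair with coefficients in a uniform DCC set. One of its coefficients is $(k-1+\sum k_jb_j)/k$, where $k,k_j$ are positive integers, $b_j\in\Gamma$, and some $b_j$ equals $b$. The global ACC and \cite[Lemma 5.2]{HMX14} give (1).

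For (2), replace $(X,B)$ by a $\QQ$-factorial dlt modification of the last model, and $S$ by its reduced preimage. We still have $S\le\lf B\rf$ and $\Supp S=f^{-1}(V)$. The general fiber of $(S,B_S)\to V$, where $B_S$ is the different, is an slc Calabi--Yau pair. By (1) and Theorem~\ref{thm:inputs}(2), there is a uniform even $p$ such that $pB$ is integral and $p(K_S+B_S)$ has a generator $\sigma$.

Choose $h$ in Lemma~\ref{lem:AF} to be an isomorphism at the generic points of all lc centers. Take $m=p$ and $S_1=0$, and let $S_2$ be the strict transform of $S$. A stratum of $S'-S_2$ cannot map into $V$, since it would lie in $S_2$. The pullback of $\sigma$ is a section of $\sO_{S_2}(D)$. Indeed, it is regular at the generic points of the double locus, where $h$ is an isomorphism, and in codimension one elsewhere because $D\ge\lf p(K_{X'}+B')\rf$. So $\sigma$ extends to a section of $p(K_X+B)$. Its divisor is the pullback of an effective $\QQ$-Cartier divisor on $Z$, which does not contain $V$.
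\end{proof}

\begin{lem}\label{lem:round}
There is a uniform $m_0$ with the following property. Let $(X,B)\to Z$ be a minimal fibered pair with $B\in\Gamma$, and let $m\ge m_0$ be a multiple of $r$. Then a good minimal model of $(X,B^{[m]})$ gives a minimal fibered pair $(X_m,B_m)\to Z_m$ with the same forms and with $\CC(Z_m)=\CC(Z)$. Moreover:
\begin{enumerate}
\item Its Iitaka volume is at least $2^{-\dim Z}\vol(H)$.
\item The map $Z\dashrightarrow Z_m$ induces a bijection between the $\QQ$-centers $V$ with $r_V\mid m$ on the two sides. Near their generic points it is an isomorphism, over which the two pairs are crepant.
\end{enumerate}
\end{lem}
\begin{proof}
For an lc center $V$, let $B^V$ be the part of $B$ formed by the components whose images do not contain $V$. Let $\tau$ be the supremum of the $t\in[0,1]$ for which there is a divisor $\Delta$ with
\begin{equation}\label{eq:Delta}
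0\le\Delta\sim_\RR H,\qquad V\not\subset\Supp\Delta,\qquad f^*\Delta\ge tB^V .
\end{equation}
Since $H$ is ample, $\tau>0$. We claim that $\tau$ has a uniform positive lower bound.

Suppose that $\tau<1$, and put $B'=B-\tau B^V$. The divisor $K_X+B'$ is pseudo-effective. Run an MMP to a good minimal model $X'$, with ample model $Z'$. If $V=Z$, put $V'=Z'$. Otherwise, choose an lc place $E$ of $(X,B)$ with image $V$. It is an lc place of $(X,B')$. The class of $K_X+B'$ is a limit of classes of effective divisors of order $0$ along $E$, so its asymptotic order along $E$ is zero. Thus $E$ remains an lc place on $X'$, and we let $V'$ be its image in $Z'$.

Some component of $B^V$ survives on $X'$ and has image containing $V'$. Suppose not. Choose an effective representative of the ample class on $Z'$ which contains the images of the surviving components but not $V'$. Adding the negative part, which contains all contracted divisors, we get $0\le D'\sim_\RR K_X+B'$ with $\Supp D'\supset\Supp B^V$, and with $\ord_ED'=0$ if $V\neq Z$. Then $D'+\tau B^V=f^*\Delta$ satisfies \eqref{eq:Delta} for some $t>\tau$, a contradiction.

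If the claim failed, there would be examples with $\tau_i$ strictly decreasing to $0$. Apply Lemma~\ref{lem:index}(1) to the contractions $X_i'\to Z_i'$ and the DCC set $\Gamma\cup\bigcup_i(1-\tau_i)\Gamma$. We get nonzero $b_i\in\Gamma$ such that the numbers $(1-\tau_i)b_i$ lie in a finite set. But they strictly increase along a subsequence. This proves the claim.

Now let $V$ be a $\QQ$-center with $r_V\mid m$. Then $m(B-B^V)$ is integral, and the coefficients of $B-B^{[m]}$ are less than $1/m$. By the claim, for $m\ge m_0$ there is a $\Delta$ as in \eqref{eq:Delta} with $B-B^{[m]}\le\frac12f^*\Delta$. So $R(X,B^{[m]})$ contains the sections of $\lf n(H-\frac12\Delta)\rf$ for $r\mid n$, and $H-\frac12\Delta\sim_\RR\frac12H$.

There is an ample $\QQ$-divisor $H'\le H-\frac12\Delta$ which agrees with $H$ near the generic point of $V$. The sections of a multiple of $H'$ generate the corresponding multiple of $K_X+B^{[m]}$ over a neighborhood of that point, and they embed this neighborhood. So $Z\dashrightarrow Z_m$ is an isomorphism there, and the pairs are crepant over it. Taking $V=Z$ gives the first assertion and (1).

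Conversely, let $V_m\ne Z_m$ be an lc center of $Z_m$ with a unit of degree $m$, and let $E$ be an lc place with image $V_m$. The unit is a quotient $s/s'$ of units $s,s'\in R(X_m,B_m)\subset R(X,B)$. We have $\ell_E(s)=\ell_E(s')=0$. Hence $E$ is an lc place of $(X,B)$, and $s,s'$ are units at its image $V\subset Z$. Thus $r_V\mid m$, and $V$ corresponds to $V_m$.
\end{proof}

\subsection{A decomposition of the plurigenera}

\begin{prop}\label{prop:decomp}
Let $(X,B)\to Z$ be a minimal fibered pair, and let $m\ge2$ be such that $mB$ is integral. Then every cusp form of degree $m$ on an lc center is the restriction of an element of $R(X,B)_m$, and
\[
P_m(X,B)=\sum_{V\,:\ r_V\mid m}\dim C_m(V).
\]
\end{prop}
\begin{proof}
List the lc centers as $V_1,\dots,V_k=Z$ in order of non-decreasing dimension. Let $I_l\subset R(X,B)_m$ consist of $0$ and the forms $s$ with $V_1\cup\dots\cup V_l\subset\Supp\Delta_s$. Fix $l$ and put $V=V_l$. If $r_V\nmid m$, then $I_{l-1}=I_l$. If $r_V\mid m$, then restriction embeds $I_{l-1}/I_l$ in $C_m(V)$, and we must prove surjectivity. This is clear for $l=k$, so let $l<k$.

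We use the notation of Lemma~\ref{lem:AF}. After a barycentric subdivision, every stratum of $S'$ lies in a component of $S'$ with the same image in $Z$. Let $S_1$ be the sum of the components of $S'$ whose images are among $V_1,\dots,V_{l-1}$, and $S_2$ the sum of those with image $V$. Then $H^0(D-S_1)=I_{l-1}$. Since $S'$ has simple normal crossings, every stratum of $S_2$ dominates $V$, and no stratum of $S'-S_1-S_2$ maps into $V$.

A cusp form $\psi$ on $V$ pulls back to a rational section of $\sO_{S_2}(D)$ which is regular over the generic point of $V$. In particular, it is regular at the generic points of the double locus of $S_2$. Along any other prime divisor $Q$ of $S_2$, its order is the integer
\[
m\ord_Q\Delta_\psi+\ord_Q\bigl(D-m(K_{X'}+B')\bigr).
\]
The first term is non-negative and the second exceeds $-1$, so the order is non-negative. If $Q\subset S_1$, then $Q$ maps into $\partial V$, so the first term is positive, while the second is zero. As $S_2$ is Cohen--Macaulay, $\psi$ is a section of $\sO_{S_2}(D-S_1)$. It lifts to $I_{l-1}$ by Lemma~\ref{lem:AF}.
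\end{proof}

\subsection{Subadjunction with bounded denominators}\label{sec:subadj}
Let $V$ be an lc center of positive dimension of a fibered pair with $B\in\Gamma\cap\QQ$. If $V=Z$, put $Y=Z$. Otherwise, choose a prime divisor $Y$ over $Z$ with $a(Y)=0$ and center $V$, and realize it on a $\QQ$-factorial generalized dlt model $(Z^\flat,B^\flat+\bM)$ of $Z$. Adjunction makes $Y$ a generalized lc pair. We denote its log discrepancies by $a(Q)$, and note that $a(Q)\le1$ for prime divisors $Q$ on $Y$.

We use the notation $Q\to P$ and $e_Q$ for the morphism $Y\to V^\nu$. For a prime divisor $P$ over $V$ and a form $\psi$ on $V$, put
\[
a(P)=\min_{Q\to P}a(Q)/e_Q,\qquad \ell_Q(\psi)=a(Q)+\ord_Q\Delta_\psi,
\]
\[
\ell_P(\psi)=a(P)+\ord_P\Delta_\psi=\min_{Q\to P}\ell_Q(\psi)/e_Q .
\]
If $\psi$ is a unit at $V$, then the numbers $\ell_F(\psi)$ are the log discrepancies of the generalized sub-pair $(Z,B_Z-\Delta_\psi+\bM)$, and the $\ell_Q(\psi)$ are those of its adjunction to $Y$. By \eqref{eq:ell}, the numbers $\ell_Q$ and $\ell_P$ are therefore unchanged when the fibered pair is modified away from the generic point of $V$.

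\begin{prop}\label{prop:subadj}
\leavevmode
\begin{enumerate}
\item The $a(P)$ are the log discrepancies of a generalized lc pair $(V^\nu,B_V+\bM^V)$ with log canonical divisor $H_V$. The coefficients of $B_V$ lie in a uniform DCC set, and $p\bM^V$ is b-Cartier for a uniform $p$.
\item The non-klt locus of this generalized pair is the preimage of $\partial V$.
\item If $mB$ is integral and $r_V\mid m$, then $\{mH_V\}\le B_V$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1) and (2) we may assume that $V\neq Z$. Define $B_V$ by the coefficients $1-a(P)$, and $\bM^V$ by
\[
\ell_P(\theta_V)=1+\mult_P(\bK+\bM^V).
\]
The DCC assertion follows from adjunction and the ACC for generalized lc thresholds \cite[Proposition 4.9 and Theorem 1.5]{BZ16}.

Let $Y\to V'\to V^\nu$ be the Stein factorization. By the canonical bundle formula for generalized pairs \cite[Theorem 1.4]{Fil20b}, the same definitions give a generalized lc pair on $V'$, with a b-nef $\QQ$-Cartier moduli part $\bM'$. The lc centers of $V'$ map onto lc centers of $Z$, and every component of the preimage of an lc center of $Z$ is an lc center of $V'$. For this see \cite[Corollary 11]{Kol11} and, for generalized pairs, \cite[Section 2]{Xie22}. So the non-klt locus of $V'$ is the preimage of $\partial V$.

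Fix a prime divisor $P$ over $V$. We claim that for the divisors $P'\to P$ over $V'$, the number $\ell_{P'}(\theta_V)/e_{P'}$ is independent of $P'$ and lies in $\frac1p\ZZ$. To prove this, we modify the pair so that $P$ lies over an lc center.

Choose a normalized blow-up $Z_1\to Z$, which is an isomorphism over the generic point of $V$, such that $P$ is a divisor on the normalization of the strict transform $V_1$. Choose an effective Cartier divisor $N$ on $Z_1$ which contains the exceptional locus and the image of $P$, but not $V_1$. Take a log resolution of $(X,B)$ and $N$ which dominates $Z_1$. Give coefficient $1$ to the exceptional divisors and to all divisors over $N$, and keep the other coefficients of $B$. A good minimal model of this pair over $Z_1$, mapped to its ample model over $Z_1$, is a fibered pair $(X^+,B^+)\to Z^+$ with $B^+\in\Gamma\cap\QQ$. It is crepant to the given one over $Z_1\setminus N$.

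Every component of the preimage of $N$ in $Z^+$ is an lc center. So is the strict transform $V^+$ of $V$. The center $V_P$ of $P$ has codimension one in $V^+$, so it is a component of the intersection of $V^+$ with one of those components. Hence $V_P$ is an lc center. By the description of the non-klt locus above, applied to $Z^+$, we have $a^+(P')=0$ for every $P'\to P$. Therefore
\[
\ell_{P'}(\theta_V)=e_{P'}\ord_P\Delta^+_{\theta_V}.
\]
By Lemma~\ref{lem:index} we have $r_V\mid p$, and there is a unit of degree $p$ at $V_P$. So $p\Delta^+_{\theta_V}$ is principal at the generic point of $V_P$. This proves the claim.

The claim says that $\bM'$ is the pullback of $\bM^V$, that $a(P')=e_{P'}a(P)$, and that $p\bM^V$ has integer coefficients. Choose an equivariant model of the Galois closure of $V'\to V^\nu$ to which the pullback of $\bM'$ descends. Then $\bM^V$ descends to a nef $\QQ$-Cartier divisor on the quotient. This proves (1) and (2).

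For (3), we may take $H=\Delta_{\theta_V}$. Consider a variety over $Z$ with a boundary. The inequality between the fractional part of the pullback of $mH$ and the boundary is equivalent to the following implication, for all prime divisors $P$ on the variety and all $x\in\ZZ+m\ord_PH$:
\begin{equation}\label{eq:star}
x+a(P)>0\ \Longrightarrow\ x\ge0 .
\end{equation}
This property passes from a divisor $Q$ to a divisor $P$ with $Q\to P$, because $a(Q)\ge e_Qa(P)$. It holds on $X$, where $mf^*H$ is integral, and hence on $Z$. It holds on $Z^\flat$ because the extracted divisors have $a=0$. It remains to check it on $Y$, when $V\ne Z$.

Let $Q\subset Y$ be a prime divisor with $a(Q)>0$. At its generic point $(Z^\flat,Y)$ is plt, with a cyclic quotient singularity of some order $k$. By the formula for the different,
\[
\ord_Q\lf mH\rf\in\tfrac1k\ZZ,\qquad
a(Q)+\ord_Q\{mH\}\le a(Q)+\ord_Q(B^\flat-Y)\le\tfrac1k,
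\]
where the roundings are taken on $Z^\flat$ and then restricted to $Y$. If $x+a(Q)>0$, then $x-\ord_Q\{mH\}$ is an element of $\frac1k\ZZ$ greater than $-\frac1k$. Hence $x\ge0$.
\end{proof}

The following application uses K\"uchle's argument for multipoint Seshadri constants \cite{Kuc96}.

\begin{cor}\label{cor:eff}
There are uniform $m_1\ge2$ and $c>0$ with the following property. Let $V$ be an lc center of dimension $n$ of a minimal fibered pair with $B\in\Gamma$. Let $m\ge m_1$ be a multiple of $r_V$ such that $mB$ is integral. Then
\[
\dim C_m(V)\ge c\,\vol(H_V)\,m^n,
\]
and the ratios of the elements of $C_m(V)$ generate $\CC(V)$.
\end{cor}
\begin{proof}
If $n=0$, then $\dim C_m(V)=1$. Let $n>0$. We work on a sufficiently high log resolution $\widetilde V$ and put $L=(m-1)H_V$. The sections of
\[
K_{\widetilde V}+\lceil L+\bM^V_{\widetilde V}\rceil
\]
are the forms of degree $m$ with $m\ord_P\Delta_\psi+a(P)>0$ for all $P\subset\widetilde V$. They are cusp forms, by \eqref{eq:star} and Proposition~\ref{prop:subadj}(2).

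By Theorem~\ref{thm:gpairs}(1), there is a uniform $N$ such that $\vol(H_V)\ge N^{-n}$ and $H_V\cdot C\ge\frac1N\mult_xC$ for every curve $C$ through a general point $x$. Let $m>8nN$. Then $k=\lf L^n/(4n)^n\rf$ is at least $2$. Take general points $x_1,\dots,x_k$. Since $L^n>(k-1)(4n)^n$, for each $i$ there is $0\le D_i\sim_\QQ L$ with multiplicity at least $4n$ at all $x_j$, $j\ne i$. By generality we may assume that $x_i\notin\Supp D_i$.

Suppose that a curve $C$ contains at least two of the points. Let $x_i$ be one at which its multiplicity is positive and least. Intersecting with $D_i$ gives
\[
L\cdot C\ge 2n\sum_j\mult_{x_j}C .
\]
The same inequality holds if $C$ contains at most one of the points, by the choice of $m$. So on the blow-up of the points, with exceptional divisors $E_j$, the divisor $L-n\sum E_j$ is nef and big. By Kawamata--Viehweg vanishing, the sections above separate $x_1,\dots,x_k$. Both assertions follow.
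\end{proof}

From now on $p$, $m_1$ and $c$ are chosen for $\widetilde\Gamma$, so that they apply to all the pairs $(X_m,B_m)$ of Lemma~\ref{lem:round}. We put $m_2=\max\{m_0,m_1\}$.

\section{Pairs with bounded Iitaka volume}\label{sec:family}
In this section $(X_i,B_i)\to Z_i$ is a sequence of minimal fibered pairs with $B_i\in\Gamma$. We assume that $\kappa=\dim Z_i$ and $r$ are constant and that the Iitaka volumes are bounded.

After passing to a subsequence, any bounded sequence of geometric data consists of the fibers, over points $t_i$, of a family over a variety $T$. By Noetherian induction, we may assume that every nonempty open subset of $T$ contains all but finitely many $t_i$. We may then shrink $T$, make a generically finite base change, or change $T$ to accommodate further bounded data. Each of these operations only costs a further subsequence.

\subsection{Monomial conditions}\label{sec:monomial}
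Let $(W_i,\Sigma_i)$ be the bounded model of $Z_i$ given by Theorem~\ref{thm:gpairs}(2), and $M_i$ the trace of the moduli part on it. The negativity lemma gives $a(F)\ge A_{\Sigma_i}(F)$ for all $F$.

Let $F$ be a prime divisor on $W_i$ not contained in $\Sigma_i$. It is a divisor on $Z_i$ with $a(F)=1$. A prime divisor $E$ on $X_i$ dominating $F$ satisfies $1\ge a(E)\ge e_E$. Therefore
\begin{equation}\label{eq:offSigma}
e_E=1,\qquad\mult_EB_i=0,\qquad\ell_F=\ell_E .
\end{equation}
In particular, $rM_i$ is integral outside $\Sigma_i$. By Kawamata--Viehweg vanishing, $K_{W_i}+\lceil rM_i\rceil+kA_i$ has a nonzero section for some $1\le k\le\kappa+1$, where $A_i$ is the very ample divisor of Theorem~\ref{thm:gpairs}(2). This divisor has bounded degree. Multiplying $\theta$ by a rational function changes $rM_i$ by a principal divisor. So we may assume that $K_{W_i}$ and $M_i$ have bounded supports and coefficients in a finite set.

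We obtain a log smooth family $(\sW,\Sigma)\to T$ and a $\QQ$-divisor $M$, with fibers $(W_i,\Sigma_i)$ and $M_i$ over $t_i$. On any fiber $\sW_t$, for a symbol $\psi=\varphi\theta^{n/r}$, put
\[
G_\psi=\tfrac1n\ddiv\varphi+(K_{\sW/T}+\Sigma+M)_t .
\]
For $t=t_i$ we have
\begin{equation}\label{eq:ellG}
\ell_F(\psi)=A_\Sigma(F)+\ord_FG_\psi .
\end{equation}

Let $\sT$ be the set of triples $(u,b,\delta)$, where $u$ is a positive integer multiple of the valuation of a toroidal divisor, $b\in\overline\Gamma$, and $\delta\in\frac1p\ZZ_{\ge0}$. We compare two triples only if their valuations have the same center. In that case we compare the weights of $u$, and the numbers $b$ and $\delta$, componentwise. Lemma~\ref{lem:wqo} applies to $\sT$.

For a finite set $\sC\subset\sT$, let $R(\sC;t)$ be the graded ring defined by the conditions
\[
G_\psi\ge0,\qquad u(G_\psi)\ge1-b-\delta\quad\text{for all }(u,b,\delta)\in\sC .
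\]
The condition given by a triple implies the conditions given by all larger triples. The ring $R(\sC;t)$ is the section ring, in degrees divisible by $r$, of a divisor $K+\Theta+M$ on a toroidal blow-up of $\sW$, where $\Theta$ is a boundary independent of $t$. So Lemma~\ref{lem:inv} applies to it.

Let $E\to F$ be a vertical prime divisor on $X_i$, with coefficient $b_E\ge0$ in $B_i$. By \eqref{eq:ell},
\[
\ell_E(\psi)=e_E\,\ell_F(\psi)+\delta_E ,
\]
where $\delta_E\in\frac1p\ZZ_{\ge0}$ does not depend on $\psi$. A form lies in $R(X_i,B_i)$ exactly when $\ell_E(\psi)\ge1-b_E$ for all such $E$. These inequalities imply $G_\psi\ge0$, since $a\ge A_\Sigma$. Conversely, if $G_\psi\ge0$, then by \eqref{eq:ellG} they are automatic for non-toroidal $F$.

Let $\sC_i$ be the finite set of triples $(e_E\ord_F,b_E,\delta_E)$ with $F$ toroidal. Let $\sC_i^{[m]}$ be obtained from it by replacing each $b$ by $\lf mb\rf/m$. We have shown that, for $r\mid m$,
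\[
R(X_i,B_i)=R(\sC_i;t_i),\qquad R(X_i,B_i^{[m]})=R(\sC_i^{[m]};t_i).
\]
Pass to a subsequence as in Lemma~\ref{lem:wqo}(2). Rounding down preserves the order, so
\begin{equation}\label{eq:nested}
R(\sC_i;t)\subset R(\sC_j;t),\qquad R(\sC_i^{[m]};t)\subset R(\sC_j^{[m]};t)
\qquad\text{for all $i<j$, $m$ and $t$.}
\end{equation}

\subsection{Comparison of cusp forms}

\begin{prop}\label{prop:compare}
After passing to a subsequence, $P_m(X_i,B_i)\le P_m(X_j,B_j)$ for all $i<j$ and all $m\ge m_2$.
\end{prop}
\begin{proof}
We may assume that $r\mid m$. Let $Z_{i,m}$ be the base given by Lemma~\ref{lem:round}. By that lemma and Proposition~\ref{prop:decomp},
\begin{equation}\label{eq:sum}
P_m(X_i,B_i)=\sum_{V}\dim C_m(V_{i,m}).
\end{equation}
Here $V$ runs over the $\QQ$-centers of $Z_i$ with $r_V\mid m$, and $V_{i,m}$ is its transform on $Z_{i,m}$. We compare these sums term by term. All subsequences are chosen in Steps 1 and 2, which do not depend on $m$.

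\medskip
\noindent\textbf{Step 1.} We put the $\QQ$-centers in families.

Let $V\ne Z_i$ be a $\QQ$-center, and let $F$ be a divisor with center $V$ and $a(F)=0$. Then $F$ is toroidal. Let $Y$ be the divisor obtained by blowing up the center of $F$ on $W_i$. For homogeneous $s\in R(X_i,B_i)$, \eqref{eq:ellG} shows that $\ell_F(s)=0$ if and only if $\ell_Y(s)=0$. Some $s_0$ satisfies these conditions, because $V$ is a $\QQ$-center and $H$ is ample. Hence $a(Y)=0$. Moreover, the centers of $F$ and $Y$ meet the affine variety $Z_i\setminus\Supp\Delta_{s_0}$ and have the same ideal in its coordinate ring $R(X_i,B_i)[s_0^{-1}]_0$. So $Y$ has center $V$.

There are only finitely many choices for $Y$. After a toroidal blow-up, which does not affect the rings $R(\sC;t)$, they are all components of $\Sigma$. We let $\sW$ itself correspond to $V=Z_i$. Along a subsequence, one fixed set of these varieties $\sY$ corresponds bijectively to the $\QQ$-centers of every $Z_i$, with $r_V$ and $\dim V$ independent of $i$.

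Fix one $\sY$. We may assume that $\dim V>0$, since otherwise its term in \eqref{eq:sum} is $1$. Let $\Sigma_Y$ be the reduced boundary induced by $\Sigma$ on $\sY$. By adjunction and \eqref{eq:ellG}, every unit $\psi$ at $V$ satisfies
\begin{equation}\label{eq:ellQ}
\ell_Q(\psi)=A_{\Sigma_Y}(Q)+\ord_Q(G_\psi|_Y).
\end{equation}

Fix a multiple $n\ge m_2$ of $p$. Apply Lemma~\ref{lem:round}, Proposition~\ref{prop:decomp} and Corollary~\ref{cor:eff} in degrees $n$ and $n+r_V$. They show that $R(X_i,B_i)$ contains units at $V$ in both degrees, and that the ratios of the restrictions of its elements of degree $n$ generate $\CC(V)$. Take $\theta_V$ to be the quotient of two such units. All these sections belong to linear systems of bounded degree on $W_i$. So we may assume that the divisors $G_{\theta_V}$ form a family, and that the maps $\sY_{t_i}\dashrightarrow V$ are, birationally, the fibers of a dominant map $\sY\dashrightarrow\sV$ over $T$.

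\medskip
\noindent\textbf{Step 2.} We put the moduli parts $\bM^V$ in a family.

Apply toroidalization \cite[Theorem 1.1]{ADK13} and \cite[Proposition 4.4]{AK00} to the geometric generic fiber, and spread out. We get a birational morphism $\mu\colon\sY'\to\sY$ and a family of equidimensional toroidal morphisms
\[
\pi\colon(\sY',\Sigma')\to(\sV,\Sigma_V)
\]
of constant combinatorial type. Here $(\sV,\Sigma_V)\to T$ is a log smooth family, and $\Sigma'$ contains the exceptional locus of $\mu$ and the preimages of $\Sigma_Y$ and $\Supp(G_{\theta_V}|_\sY)$. For $Q\to P$ on any fiber,
\begin{equation}\label{eq:logsmooth}
A_{\Sigma_Y}(Q)\ge A_{\Sigma'}(Q)\ge e_QA_{\Sigma_V}(P).
\end{equation}
The second inequality holds because $\pi$ is log smooth: a local generator of the log canonical sheaf upstairs is the wedge product of the pullback of a generator downstairs with logarithmic $1$-forms.

The $\QQ$-Cartier divisor
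\[
G'=K_{\sY'}+\Sigma'-\mu^*(K_\sY+\Sigma_Y)+\mu^*(G_{\theta_V}|_\sY)
\]
is supported on $\Sigma'$. Over $t_i$ we have $\ell_Q(\theta_V)=A_{\Sigma'}(Q)+\ord_QG'$, by \eqref{eq:ellQ}. If $Q$ dominates $V$, then $\ell_Q(\theta_V)=a(Q)\ge0$, so the horizontal part of $G'$ is effective. Since $\pi$ is equidimensional, there is a largest $\QQ$-divisor $\Lambda$ supported on $\Sigma_V$ with $\pi^*\Lambda\le G'$.

For a form $\psi=\varphi\theta_V^{n/r_V}$ of any degree $n$ on $V$, put $\Lambda_\psi=\Lambda+\frac1n\ddiv\varphi$. For $Q\to P$ we then have
\begin{equation}\label{eq:QP}
\ell_Q(\psi)=A_{\Sigma'}(Q)+\delta_Q+e_Q\ord_P\Lambda_\psi,\qquad \delta_Q:=\ord_Q(G'-\pi^*\Lambda)\ge0 .
\end{equation}
We claim that on every $\sV_{t_i}$, and for every $P$ over it,
\begin{equation}\label{eq:ellP}
\ell_P(\psi)=A_{\Sigma_V}(P)+\ord_P\Lambda_\psi .
\end{equation}
The inequality $\ge$ follows from \eqref{eq:logsmooth} and \eqref{eq:QP}. If $P$ lies on $\sV_{t_i}$, then some component $Q$ of $\pi^{-1}(P)$ has $\delta_Q=0$, and this component gives equality. So the trace of $\bM^V$ on $\sV_{t_i}$ is the restriction of
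\[
M^V:=\Lambda-K_{\sV/T}-\Sigma_V .
\]
By the negativity lemma, a nef b-divisor is at most the pullback of its trace. This gives the inequality $\le$ in \eqref{eq:ellP}. Thus $\bM^V$ descends to $\sV_{t_i}$, and $M^V$ is nef on every $\sV_{t_i}$.

\medskip
Now fix $i<j$ and a multiple $m\ge m_2$ of $r_V$. We write $a^i$ and $a^j$ for the log discrepancies attached to $Z_{i,m}$ and $Z_{j,m}$.

\medskip
\noindent\textbf{Step 3.} We show that every toroidal divisor $Q$ of $(\sY',\Sigma')$ satisfies
\begin{equation}\label{eq:aQ}
\min\{1,a^i(Q)\}\ge\min\{1,a^j(Q)\}.
\end{equation}

Let $F$ be a toroidal divisor of $(\sW,\Sigma)$. Then $a^i(F)$ is the minimum of $\ord_FG_s$ over the forms $s\in R(\sC_i^{[m]};t_i)$. By Lemma~\ref{lem:inv}(2), the number $\min\{1,a^i(F)\}$ can also be computed from $R(\sC_i^{[m]};t_j)$. So \eqref{eq:nested} gives \eqref{eq:aQ} with $F$ in place of $Q$.

Choose a basis $\{s_\alpha\}$ of a sufficiently divisible graded piece of $R(X_i,B_i^{[m]})$. The divisors $\Delta_{s_\alpha}$ have no common point on $Z_{i,m}$. Therefore
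\[
a^i(F)=\min_\alpha\ell_F(s_\alpha),\qquad
a^i(Q)=\min\{\ell_Q(s_\alpha)\mid Y\not\subset\Supp G_{s_\alpha}\},
\]
and similarly for $j$. By \eqref{eq:ellQ} and \eqref{eq:logsmooth}, we get for all $Q$ and $P$
\begin{equation}\label{eq:lower}
a^i(Q)\ge A_{\Sigma_Y}(Q),\qquad a^i(P)\ge A_{\Sigma_V}(P),
\end{equation}
and similarly for $j$. So both sides of \eqref{eq:aQ} equal $1$ unless $Q$ is toroidal for $(\sY,\Sigma_Y)$. Assume that it is.

If $\sY=\sW$ we are done. Otherwise, let $F_k$ be the toroidal divisor of $(\sW,\Sigma)$ which has the weights of $Q$, together with weight $k$ along $\sY$. Let $G$ be an effective divisor on a fiber. As $k\to\infty$, the number $\ord_{F_k}G$ tends to $\ord_Q(G|_Y)$ if $Y\not\subset\Supp G$, and to $\infty$ otherwise. Hence $a^i(F_k)\to a^i(Q)$ and $a^j(F_k)\to a^j(Q)$. This proves \eqref{eq:aQ}.

\medskip
\noindent\textbf{Step 4.} We construct a divisor $L$ such that
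\begin{equation}\label{eq:chain}
\dim C_m(V_{i,m})\le h^0(mL_{t_i})=h^0(mL_{t_j})\le\dim C_m(V_{j,m}).
\end{equation}

Let $\mathcal P$ be the finite set of toroidal divisors of $(\sV,\Sigma_V)$ which appear on $V_{i,m}^\nu$. Replace $\sV$ by a smooth toroidal blow-up on which they appear, and $\Lambda$ by its pullback. This does not affect \eqref{eq:logsmooth}--\eqref{eq:ellP}.

For each component $P$ of $\Sigma_V$, let $\alpha_P$ be the least positive element of $\ord_P\Lambda+\frac1m\ZZ$, subject to $\alpha_P\ge a^i(P)$ if $P\in\mathcal P$. Then $\alpha_P\le1$. This is clear unless $P\in\mathcal P$ and $a^i(P)>0$. In that case $\ord_P\Lambda=a^i(P)+\ord_PH_V$, so Proposition~\ref{prop:subadj}(3) gives
\[
\alpha_P=a^i(P)+\tfrac1m\{m\ord_PH_V\}\le1 .
\]
Put
\[
L=\Lambda-\sum_P\alpha_PP=K_{\sV/T}+\sum_P(1-\alpha_P)P+M^V .
\]
The divisor $mL$ is integral, and the boundary has coefficients in $[0,1)$. The sections of the multiples of $mL$ are the forms with $\Lambda_\psi\ge\sum\alpha_PP$.

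A cusp form on $V_{i,m}$ satisfies $\ell_P(\psi)\ge a^i(P)$ and $\ell_P(\psi)>0$ for every $P$, by Proposition~\ref{prop:subadj}(2). With \eqref{eq:ellP} and \eqref{eq:lower}, this shows that $C_m(V_{i,m})\subset H^0(mL_{t_i})$. So $L_{t_i}$ is big by Corollary~\ref{cor:eff}, and Lemma~\ref{lem:inv}(3) gives the equality in \eqref{eq:chain}.

It remains to prove the last inequality. A section of a multiple of $mL_{t_i}$ satisfies $\ell_P\ge a^i(P)$ for every prime divisor $P$ on $V_{i,m}^\nu$. For $P\in\mathcal P$ this holds by construction, and the other $P$ are not toroidal, so that $\ell_P\ge1$. The divisor of the section on $V^\nu_{i,m}$ is therefore effective, and $\ell_P\ge a^i(P)$ holds for every $P$ over $V$. By Lemma~\ref{lem:inv}(2), every nonzero $\psi\in H^0(mL_{t_j})$ satisfies
\[
\ell_P(\psi)\ge\min\{1,a^i(P)\}\qquad\text{for all toroidal }P .
\]

Let $P$ be a prime divisor on $V^\nu_{j,m}$. Choose a divisor $Q\to P$ on the model of $Y$ used in Section~\ref{sec:subadj} for $Z_{j,m}$, so that $a^j(Q)\le1$. If $Q$ is not toroidal for $\Sigma'$, then $\ell_Q(\psi)\ge1\ge a^j(Q)$ by \eqref{eq:QP}. If $Q$ is toroidal, then so is $P$, and the numbers $e_Q$ and $\delta_Q$ are the same on all fibers. Applying \eqref{eq:QP} and \eqref{eq:ellP} over $t_i$ gives $a^i(Q)=\delta_Q+e_Qa^i(P)$. Hence, by \eqref{eq:aQ},
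\[
\ell_Q(\psi)=\delta_Q+e_Q\ell_P(\psi)\ge\min\{1,a^i(Q)\}\ge a^j(Q).
\]
In both cases $e_Q\ord_P\Delta_\psi=\ell_Q(\psi)-a^j(Q)\ge0$. So $\Delta_\psi$ is effective on $V_{j,m}^\nu$.

Finally, all the $\alpha_P$ are positive, so \eqref{eq:ellP} gives $\ell_P(\psi)>0$ for every $P$ over $V$. Thus $\Supp\Delta_\psi$ contains the non-klt locus of $V_{j,m}^\nu$. By Proposition~\ref{prop:subadj}(2), $\psi$ is a cusp form. This proves \eqref{eq:chain}, and summing over $\sY$ in \eqref{eq:sum} completes the proof.
\end{proof}

\section{Ordering and accumulation properties}\label{sec:proofs}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:finite}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $0,1\in\Gamma$ and that the Iitaka dimension $\kappa$ is constant. There is nothing to prove if $\kappa=-\infty$. Otherwise, replace each pair by a good minimal model.

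If $\kappa=0$, then $B_i$ is rational and $K_{X_i}+B_i\sim_\QQ0$. The plurigenera are determined by the index, which is bounded by Theorem~\ref{thm:inputs}(2). So only finitely many sequences occur.

Let $\kappa>0$. We may assume that $r$ is constant. We may also assume that $P_m(X_i,B_i)$ is non-decreasing in $i$ for each of the finitely many $m<m_2$. If the Iitaka volumes $v_i$ are bounded, we conclude by Proposition~\ref{prop:compare}.

Otherwise we may assume that $v_i\to\infty$. All plurigenera vanish for $r\nmid m$. For $r\mid m$ and $m\ge m_2$, Lemma~\ref{lem:round}(1) and Corollary~\ref{cor:eff}, applied to the center $Z_{j,m}$, give
\[
P_m(X_j,B_j)\ge2^{-\kappa}c\,v_j\,m^\kappa .
\]
For each $i$ there is a constant $c_i$ with $P_m(X_i,B_i)\le c_im^\kappa$ for all $m$. It suffices to choose a subsequence such that $2^{-\kappa}c\,v_j\ge c_i$ whenever $i<j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
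Part (1) holds for every subset of a well-quasi-ordered set.

For (2), the case $\kappa=0$ was treated above. Suppose that the pairs $(X_i,B_i)$ have the same $\kappa>0$ and the same Iitaka volume, but pairwise distinct sequences of plurigenera. We may assume that we are in the situation of Section~\ref{sec:monomial} and that the conclusion of Theorem~\ref{thm:main} holds. By Lemma~\ref{lem:inv}(1), the rings $R(\sC_1;t_j)\subset R(\sC_j;t_j)$ have the same volume. So they are equal, by \cite[Theorem A]{FKL16}.

Fix $m$. By upper semicontinuity, for $j\gg0$,
\[
P_m(X_j,B_j)=\dim R(\sC_1;t_j)_m\le\dim R(\sC_1;t_1)_m=P_m(X_1,B_1).
\]
Since $P_m(X_j,B_j)$ is non-decreasing in $j$, it is constant. This holds for every $m$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:closed}}
We need to remove boundary components of coefficient $1$. The idea of blowing up their intersections with a very ample divisor is taken from \cite[Lemma 2.12]{CHL25}, where the base is a curve.

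\begin{lem}\label{lem:contract}
Let $f\colon(X,B)\to Z$ be a fibered pair such that $\dim f(S)<d-1$ for every component $S$ of $\lf B\rf$. Then $(X,B)$ is crepant to a projective lc pair whose coefficients are among those of $B-\lf B\rf$.
\end{lem}
\begin{proof}
Choose $k>0$ such that $k\lf B\rf$ is Cartier, and a general very ample divisor $A$ such that $A-k\lf B\rf$ is very ample. The pair $(X,B+A)$ is dlt. Take a log resolution of it which extracts only divisors of positive log discrepancy. Then blow up, one after another, the intersections of the transforms of $A$ and $S$, for the components $S$ of $\lf B\rf$. Let $h\colon X'\to X$ be the resulting morphism, and $E$ the sum of the exceptional divisors of these last blow-ups. The components of $E$ have log discrepancy $1$ for $(X,B)$ and $0$ for $(X,B+A)$.

Let $\Theta$ be the strict transform of $B+A$, plus all exceptional divisors not in $E$. Then
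\[
K_{X'}+\Theta\sim_{\RR,Z}h^*A-E+N,
\]
where $N\ge0$ is supported exactly on the exceptional divisors not in $E$. Over an open subset of $Z$, the sections of the $n$-th multiple of the right-hand side are the sections of $nA$ vanishing to order at least $n$ along $E$. For $n=1$ they include $k\lf B\rf+|A-k\lf B\rf|$, so the divisor is big over $Z$. By Theorem~\ref{thm:inputs}(1) it has an ample model $X''$ over $Z$, and $X'\dashrightarrow X''$ is a birational contraction. It contracts $N$, which is a fixed divisor.

It also contracts each $S$. Indeed, let $s_A$ be the section defining $A$, and let $s$ be a section of degree $n$ as above. Then $s|_S$ vanishes to order at least $n$ along $A\cap S$. So $(s/s_A^n)|_S$ is a regular function, and it is constant on the connected components of the fibers of $S\to Z$. Hence the image of $S$ in $X''$ has dimension $\dim f(S)<d-1$.

Write $K_{X'}+B'=h^*(K_X+B)$ and let $B''$ be the pushforward of $B'$ to $X''$. Its coefficients are as required. The divisor $K_{X'}+B'$ is pulled back from $Z$, up to $\QQ$-linear equivalence, and this relation pushes forward to $X''$. So $(X'',B'')$ is crepant to $(X,B)$.
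\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Let $(X_i^0,B_i^0)$ be projective lc pairs of dimension $d$ and Iitaka dimension $\kappa$, with $B_i^0\in\Gamma$, whose Iitaka volumes $v_i$ converge to $v$. Apply Section~\ref{sec:monomial} to good minimal models $(X_i,B_i)$, with the coefficient set $\Gamma\cup\{0,1\}$. By Lemma~\ref{lem:inv}(1), the volume $\vol(\sC)$ of $R(\sC;t_i)$ is independent of $i$. In particular $\vol(\sC_i)=v_i$.

\medskip
\noindent\textbf{Step 1.} We find a finite set $\sC_\infty$ with $\vol(\sC_\infty)=v$.

Let $b_i(u,\delta)$ be the least $b$ with $(u,b,\delta)\in\sC_i$, or $1$ if there is none. There are countably many pairs $(u,\delta)$. By a diagonal argument, we may assume that each sequence $b_i(u,\delta)$ is eventually non-decreasing, with limit $b(u,\delta)$. Let $\sC_\infty$ be the set of minimal elements among the triples $(u,b(u,\delta),\delta)$ with $b(u,\delta)<1$. It is finite by Lemma~\ref{lem:wqo}(1). Each of its elements lies above an element of $\sC_j$ for $j\gg0$, and so above an element of every $\sC_i$. Therefore $v_i\le\vol(\sC_\infty)$.

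For the reverse inequality we work over $t_1$. By bigness, there are $s_0\in R(\sC_\infty;t_1)$ and $\eta>0$ such that $G_{s_0}-\eta\Sigma$ is effective and satisfies the conditions of $\sC_\infty$. Fix a rational $0<\epsilon<1$. For any form $\psi\in R(\sC_\infty;t_1)$, the divisor $G=(1-\epsilon)G_\psi+\epsilon G_{s_0}$ satisfies
\[
u(G)\ge\max\{0,\,1-b(u,\delta)-\delta\}+\epsilon\eta\,u(\Sigma)\qquad\text{for all }(u,\delta).
\]
So $G$ satisfies the condition of a triple $(u,b,\delta)\in\sC_i$ whenever $\delta\ge1$ or $\epsilon\eta\,u(\Sigma)\ge1$. Only finitely many $(u,\delta)$ remain, and for these $b_i(u,\delta)\ge b(u,\delta)-\epsilon\eta$ once $i\gg0$. For such $i$, multiplication by a power of $s_0$ embeds $R(\sC_\infty;t_1)_{(1-\epsilon)n}$ in $R(\sC_i;t_1)_n$ for all divisible $n$. Hence $v_i\ge(1-\epsilon)^\kappa\vol(\sC_\infty)$, and $\vol(\sC_\infty)=v$.

\medskip
\noindent\textbf{Step 2.} We realize $\sC_\infty$ by a pair with coefficients in $\overline\Gamma\cup\{1\}$.

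Fix $i\gg0$. For each $(u,b,\delta)\in\sC_\infty$ there is a prime divisor $E\to F$ on $X_i$ with $e_E\ord_F=u$ and $\delta_E=\delta$. Choose one and give it coefficient $b$. Give coefficient $1$ to the other divisors on $X_i$ lying over toroidal divisors, and keep the remaining coefficients of $B_i$. Pass to a log resolution and give the exceptional divisors coefficient $1$. Call the resulting lc pair $(X_\infty,B_\infty)$.

The homogeneous elements of $R(X_\infty,B_\infty)$ are forms, since the horizontal boundary on $X_i$ is unchanged. They satisfy $G_\psi\ge0$: along $\Sigma$ by log canonicity, and elsewhere by \eqref{eq:offSigma}. Conversely, $G_\psi\ge0$ implies $\ell_E(\psi)\ge0$ for every $E$, so the divisors of coefficient $1$ impose no further conditions. As in Section~\ref{sec:monomial}, we conclude that $R(X_\infty,B_\infty)=R(\sC_\infty;t_i)$. So this pair has Iitaka dimension $\kappa$ and Iitaka volume $v$. If $1\in\overline\Gamma$, we are done.

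\medskip
\noindent\textbf{Step 3.} Assume that $1\notin\overline\Gamma$. It suffices to check that Lemma~\ref{lem:contract} applies to a good minimal model of $(X_\infty,B_\infty)$.

Since $\kappa<d$, the hypothesis of the lemma can fail only if $\kappa=d-1$ and there is a horizontal component $E$ of coefficient $1$. The generic fiber is then a curve, so $E$ is a horizontal component of $\lf B_i\rf$. Every nonzero homogeneous $s\in R(X_i^0,B_i^0)$ has $\ell_E(s)=0$. So $E$ is an lc place of $(X_i^0,B_i^0)$, and no such $s$ vanishes along its center on $X_i^0$. Taking ratios, we embed $\CC(Z_i)$ in the function field of this center. The center therefore has dimension $d-1$, and it is a component of $B_i^0$ with coefficient $1$. This contradicts $1\notin\Gamma$.

We have shown that $v\in\Ivol_\lc^{\overline\Gamma}(d,\kappa)$. Finally, the Iitaka volume of a pair with rational boundary is the volume of an ample $\QQ$-Cartier divisor, so it is rational.
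\end{proof}

\section{Remarks on generalized pairs}\label{sec:remarks}
The DCC hypothesis in Theorem~\ref{thm:main} is necessary, as one sees from a curve of genus two with one boundary point. The next example shows that the theorem does not extend to generalized lc pairs. It is in the spirit of the unboundedness examples of Birkar and Hacon \cite{BH22}.

\begin{ex}\label{ex:gen}
Let $W$ be the blow-up, at the vertex, of the projective cone over a smooth plane cubic $C$. Let $E$ be the exceptional curve, $H$ the pullback of the hyperplane class, and $G\in|2H|$ a general member. Then $(W,E+G)$ is log smooth and $K_W+E+G\sim H$.

For a prime $q$, let $M_q$ be a divisor of order $q$ in $\operatorname{Pic}^0(C)$, and use the same letter for its pullback to $W$. The generalized lc pairs $(W,E+G+M_q)$ have nef Cartier moduli parts and volume $3$. Their plurigenera are
\[
h^0\bigl(m(H+M_q)\bigr)=\sum_{k=0}^mh^0\bigl(C,\sO_C(k)\otimes\sO_C(mM_q)\bigr)
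=\frac{3m(m+1)}2+
\begin{cases}1&\text{if }q\mid m,\\0&\text{if }q\nmid m.\end{cases}
\]
As $q$ varies, these sequences are pairwise incomparable. So Theorem~\ref{thm:main} and both parts of Corollary~\ref{cor:finite} fail for this class.
\end{ex}

The failure is caused by the unbounded index at the vertex of the cone, which is an lc center. For the base of an Iitaka fibration this is excluded by Lemma~\ref{lem:index}.

\end{document}
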